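\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Qbar}{\overline{\bQ}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
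\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{An Elkies theorem for orthogonal Shimura varieties over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Elkies' theorem on supersingular primes from Shimura curves to orthogonal Shimura varieties of any odd dimension over any totally real field. For a point with a suitable real place we prove a dichotomy: either a power of Frobenius has eigenvalue $-1$ at infinitely many primes, or the Galois representation is of an explicit exceptional type at some place. For K3 surfaces without exceptional places, this gives infinitely many primes where the Picard rank exceeds Charles' lower bound. The proof applies Hilbert reciprocity to the Hecke translates of one rational function, and uses no integral model at the bad primes.
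\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

An elliptic curve over a number field with a real place has infinitely many supersingular primes \cite{Elk87,Elk89}. The analogue for abelian surfaces with quaternionic multiplication of discriminant $6$ is due to Baba and Granath \cite{BG} and Chen \cite{Chen1}, under conditions at $2$ and $3$. Other Shimura curves of genus zero are treated in \cite{LMPT,Chen2}. In \cite{Chen3} the genus is arbitrary, the totally real field has narrow class number one and $2$ is inert in it, and the quaternion algebra is split at all finite places.

These results concern curves. The language of K3 surfaces gives a version of the question in higher dimension. Let $X$ be a K3 surface over a number field $L$. Write $\rk$ for the geometric Picard rank and $X_v$ for the reduction at a good place $v$. Let $T$ be the rational transcendental Hodge structure of $X$. Suppose that $F=\End(T)$ is totally real and that $\dim_FT=n+2$ is odd. This always holds when $\rk X$ is odd. Charles \cite{Cha} showed that $\rk X_v\geq \rk X+[F:\bQ]$ for almost all $v$, with equality infinitely often. The height method of \cite{SSTT} produces primes with $\rk X_v>\rk X$, so it says nothing new here. The question is whether Charles' inequality is strict infinitely often. When $n=1$ this asks for infinitely many supersingular primes. When $\rk X=1$, the computations of Costa and Tschinkel \cite{CT} suggest that it is strict with probability of order $p^{-1/2}$.

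\subsection{The main result}

Assume that the real multiplication is defined over $L$. By this we mean that $\Gamma_L=\Gal(\Qbar/L)$ acts $F$-linearly on $T(1)\otimes\widehat{\bZ}$, and that the action on $H^0(X,\Omega^2)$ embeds $F$ in $L$. This is no condition if $F=\bQ$. After a twist by a quadratic character, the Galois action becomes a family of representations $\rho_\fr:\Gamma_L\to\SO(T\otimes_FF_\fr)$, indexed by the primes $\fr$ of $F$ (see \S\ref{sec:K3}).

\begin{defn}\label{def:exc}
A place $v$ of $L$ is \emph{exceptional} if there are an element $w$ of the Weil group at $v$ and a prime $\fr$, of residue characteristic different from that of $v$, such that one of the following holds:
\begin{enumerate}
\item $-1$ is an eigenvalue of $\rho_\fr(w)$ of multiplicity greater than $2$;
\item $\rho_\fr(w)$ has an eigenvalue other than $-1$ that is conjugate over $\bQ$ to a negative real number.
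\end{enumerate}
\end{defn}

A real place is non-exceptional exactly when complex conjugation has an eigenspace of $F$-dimension $2$ on $T$. Case (2) cannot occur at a place of potentially good reduction. If $F=\bQ$, an exceptional place of good reduction and odd residue characteristic has $\rk X_v\geq\rk X+5$.

For K3 surfaces our result reads as follows.

\begin{theorem}\label{thm:K3}
Let $X/L$ and $F$ be as above. Assume that some real place of $F$ has exactly one real extension to $L$, and that no place of $L$ is exceptional. Then
\[\rk X_v\geq \rk X+3[F:\bQ]\]
for infinitely many places $v$.
\end{theorem}

The first assumption holds when $L=F$. The second concerns only decomposition groups, and the Galois image is not required to be small. In some cases it reduces to a finite check. Suppose that $F=\bQ$ and that, for one odd prime $r$, no element of the image of $\rho_r$ modulo $r$ has the eigenvalue $-1$ more than twice. Then only $\infty$, the places above $r$ and the places of bad reduction can be exceptional.

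To state the general result, let $F$ be any totally real field and $\tau:F\hookrightarrow\bR$ an embedding. Let $V$ be a quadratic space over $F$ of signature $(n,2)$ at $\tau$, with $n\geq1$ odd, and positive definite at the other real places. Put $G=\SO(V)$ and let $\Sh$ be the associated Shimura variety at infinite level. It is defined over $F$, and
\[\Sh(\bC)=G(F)\backslash\cD\times G(\bA_f),\]
where $\cD$ is the space of oriented negative planes in $V_\bR=V\otimes_{F,\tau}\bR$. Call a point $[z,g]$ \emph{general} if no nonzero vector of $V$ is orthogonal to $z$.

\begin{theorem}\label{thm:main}
Let $L\subset\bR$ be a finite extension of $F$ with exactly one real place above $\tau$. Let $x\in\Sh(\Qbar)$ be general, and let $\rho:\Gamma_L\to G(\bA_f)$ be a continuous homomorphism with $\sigma(x)=x\rho(\sigma)$ for all $\sigma$. Then at least one of the following holds:
\begin{enumerate}
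\item for infinitely many finite places $v$, some power of Frobenius at $v$ has eigenvalue $-1$ under some $\rho_\fr$ with $\fr$ prime to the residue characteristic of $v$;
\item some place of $L$ is exceptional.
\end{enumerate}
\end{theorem}

There is no hypothesis on the class number of $F$, the discriminant of $V$ or the level. When $n=1$, a point with potentially good reduction everywhere has no exceptional places, and (1) says that Frobenius has finite order on $V$ infinitely often. So for fields with one real place, the theorem includes the statement of \cite{Chen1} for every discriminant and without local conditions. We are not able to remove alternative (2) when $n\geq3$, or to treat totally imaginary $L$. Remark \ref{rem:end} describes what this leaves out.

We follow Elkies in playing a real sign against the finite places through reciprocity. We construct a quadratic extension $L_2/L_1$ and a function $\Psi$ whose divisor modulo $2$ is a sum of special divisors, and we study the Hilbert symbols of $(P\Psi)(x)$ as $P$ runs through a Hecke algebra. Hecke operators are also used to produce principal divisors in \cite{Chen3}, where the idea is attributed to Lam. Unlike the works above, we never compute a symbol at a bad prime. We show that it comes from an unramified Brauer class on a Hecke-equivariant cover, so that it factors through a finite quotient of the Hecke algebra. The cover is built from auxiliary primes $\fr$ for which $\cO_F/\fr$ behaves like $\bR$. The symbol at the real place does not factor through a finite quotient. To prove this we localize Hecke operators modulo $2$ to the centralizer of complex conjugation, an elementary case of the Brauer homomorphism of \cite{TV}. This reduces the problem to a translation along a single geodesic, as in the case of curves.

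\subsection{Notation and conventions}

We regard $F\subset L\subset\Qbar\subset\bC$, with $F$ embedded by $\tau$. The finite adeles of $F$ are denoted by $\bA_f$. For a place $v$ of $L$, we write $D_v\subset\Gamma_L$ for a decomposition group and $W_v\subset D_v$ for the Weil group, with $W_v=D_v$ if $v$ is infinite. A finite place is \emph{quiet} if no $\rho_\fr(w)$ as in Definition \ref{def:exc} has eigenvalue $-1$.

We put $Q(\nu)=(\nu,\nu)$ and denote the spinor norm by $\theta$. After translating $x$ and conjugating $\rho$, we assume $x=[z_0,1]$. We fix an integral $\cO_F$-lattice $\Lambda\subset V$ whose stabilizer $\cK\subset G(\bA_f)$ contains the compact group $\rho(\Gamma_L)$. For an integer $N\geq3$, let $K(N)\subset\cK$ be the principal congruence subgroup and $\Sh_N=\Sh/K(N)$. This is a smooth quasi-projective variety. A prime of $F$ is \emph{good} if it is odd and $\Lambda$ is unimodular there.

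\section{Preliminaries}

\subsection{The Shimura varieties}

We use three standard properties of the canonical model.

\begin{enumerate}
\item[(S1)] Complex conjugation sends $[z,g]$ to $[\bar z,g]$, where $\bar z$ is $z$ with the opposite orientation \cite{MS}.
\item[(S2)] Attach to $[z,g]$ the idele that is $\theta(g)$ at the finite places, $\pm1$ at $\tau$ according to the component of $\cD$ containing $z$, and $1$ at the other real places. Its class in $\bA_F^\times/F^\times\bA_F^{\times2}$ is well defined. An element $\sigma\in\Gamma_F$ multiplies this class by the class corresponding to $\sigma$ in class field theory \cite[2.6]{Del}.
\item[(S3)] There is an abelian scheme $A$ over a finite \'etale cover of $\Sh_N$ such that, for every prime $r$, the pullback of the local system attached to $V\otimes\bQ_r$ is contained in $\End(V_rA)$. This is the Kuga--Satake construction for the trace form of $V$ \cite[\S3]{MP16}.
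\end{enumerate}

Let $c$ be the image of complex conjugation under $\rho$. By (S1) we have $[\bar z_0,1]=[z_0,c]$. Hence $c$ is an involution in $G(F)$ with $cz_0=\bar z_0$. Write $V=V^+\perp V^-$ for its eigenspaces. Since $c$ acts on $z_0$ as a reflection, each of $V^\pm_\bR$ has one negative direction.

\begin{lemma}\label{lem:spinor}
Let $v\nmid\tau$ be a place of $L$ and $g\in D_v$. There is $a_g\in F^\times$, positive at $\tau$, such that $\theta(\rho_\fr(g))=a_g$ modulo squares for all $\fr$ not below $v$.
\end{lemma}
\begin{proof}
By (S2), the idele $(1_\infty,\theta(\rho(g)))$ is the product of some $a_g\in F^\times$, a square, and an idele supported at the place below $v$. Compare the components at $\tau$ and at $\fr$.
\end{proof}

\subsection{Twists and special divisors}\label{sec:div}

Let $Y_N$ be the variety over $L$ obtained by twisting $\Sh_N$ so that Galois acts by $\sigma*y=\sigma(y)\rho(\sigma)^{-1}$. The image of $x$ lies in $Y_N(L)$, and we denote it by $x$ again. Hecke correspondences at primes not dividing $N$ commute with the twist, so they are defined on $Y_N$ over $L$.

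The representation $V_\fr$ of $\cK$ defines a lisse sheaf $\bV_\fr$ on $Y_N$. If $y\in\Sh(\bC)$ and $\sigma\in\Aut(\bC/L)$ fixes the image of $y$ in $Y_N$, then $\sigma(y)=yh$ with $h\in K(N)\rho(\sigma)$, and $\sigma$ acts on the stalk by $h_\fr$. In particular the stalk at $x$ is $\rho_\fr$.

Let $m\in F$ be totally positive and represented by $V$. For $\nu\in V$ of norm $m$, put $\cD_\nu=\{z\in\cD:z\perp\nu\}$. For $\mu\in V\otimes\bA_f$ of norm $m$, put
\[Z(\mu)=\{[z,g]: g\mu\in V,\ g\mu\perp z\}\subset\Sh(\bC),\]
and let $Z_N(\mu)$ be its image in $Y_N$. These are the special divisors of \cite{Kud}. Each $Z(\mu)$ is a translate of the Shimura variety of some $\SO(\nu^\perp)$, or of a conjugate pair of these if $n=1$, and it is defined over $F$ in $\Sh$. We have
\[Z(-\mu)=Z(\mu),\qquad Z(\mu)g=Z(g^{-1}\mu),\qquad \sigma*Z_N(\mu)=Z_N(\rho(\sigma)\mu).\]
No translate of $x$ lies on a special divisor, because $x$ is general.

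A very general $z\in\cD_\nu$ has $z^\perp\cap V=F\nu$. Thus a very general point of $Z(\mu)$ determines $\mu$ up to sign among the vectors of norm $m$. Consequently,
\begin{equation}\label{eq:unique}
\text{if $Z_N(\mu)$ and $Z_N(\mu')$ share a geometric component, then $\mu'\in\pm K(N)\mu$.}
\end{equation}

\subsection{K3 surfaces}\label{sec:K3}

Let $X$ be as in Theorem \ref{thm:K3}, and embed $L$ in $\bR$ by the distinguished place. By \cite{Zar}, the negative of the intersection form on $T$ is the trace of an $F$-bilinear form. This makes $T$ a space $V$ as in Theorem \ref{thm:main}, and the period $x=[z_0,1]$ is general.

\begin{lemma}\label{lem:K3}
The point $x$ is algebraic, and $\sigma(x)=x\rho(\sigma)$, where $\rho:\Gamma_L\to G(\bA_f)$ is a quadratic twist of the Galois action on $T(1)\otimes\widehat\bZ$.
\end{lemma}
\begin{proof}
Let $U\supset T$ be the primitive cohomology for a polarization defined over $L$, and let $\sigma\in\Aut(\bC/L)$. The period map to the Shimura variety of $\SO(U)$ is defined over $\bQ$ \cite{MP15,Tae}. So in that variety $\sigma[z_0,1]=[z_0,u]$, where $\pm u$ is the action of $\sigma$ on $U(1)\otimes\widehat\bZ$.

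Write $\sigma(x)=[z',g']$ in $\Sh$. The map between the two Shimura varieties is defined over $F$, so there is $\gamma\in\SO(U)(\bQ)$ with $\gamma z_0=z'$ and $\gamma u=g'$. As $T$ is the smallest rational subspace whose real span contains $z_0$, the element $\gamma$ preserves $T$. It is $F$-linear on $T$, because $u$ and $g'$ are. Hence $\gamma|_T\in\pm G(F)$, and $\sigma(x)=[z_0,\pm u|_T]$ for the unique sign with $\pm u|_T\in G(\bA_f)$. This element is trivial when $\sigma$ fixes $\Qbar$, which gives both claims.
\end{proof}

\section{Auxiliary primes}

\begin{lemma}\label{lem:aux}
Let $v\nmid\tau$ be a non-exceptional place of $L$, let $g\in D_v$, and let $\Delta\in F$ be positive at $\tau$. There are infinitely many good primes $\fr$ such that $\Delta$ is a square in $F_\fr$ and the $(-1)$-eigenspace of $\rho(g)$ on $\Lambda/\fr\Lambda$ is anisotropic. If $v$ is quiet, we may require this eigenspace to be zero.
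\end{lemma}

\begin{proof}
Suppose first that $v$ is infinite. Choose a large rational prime $r$, and a place of $\Qbar$ above it whose Frobenius is complex conjugation on the Galois closure of $F(\sqrt{-1},\sqrt\Delta,\sqrt{a_g})$. The induced prime $\fr$ has residue field $\bF_r$ with $r\equiv3\pmod4$, and $\Delta$ and $a_g$ are squares there. The eigenspace has dimension $0$ or $2$. Its determinant is $\theta(\rho_\fr(g))$, which is a square by Lemma \ref{lem:spinor}. So it is anisotropic.

From now on $v$ is finite, of residue characteristic $p$.

\emph{Step 1: the eigenvalues.} By (S3), there are a finite Galois extension $L'/L$ and a semistable abelian variety $A/L'$ with $V\otimes\bQ_r\subset\End(V_rA)$ for all $r$. Let $I'$ be the inertia group of $D_v\cap\Gamma_{L'}$. For $r\neq p$ it acts unipotently on $V_rA$. The eigenvalues of Frobenius on $V_rA$ are Weil numbers independent of $r$ \cite[IX]{SGA}.

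Choose $s\in W_v\cap\Gamma_{L'}$ of nonzero degree and central in $D_v/I'$. Its eigenvalues on all the $V_\fr$ with $\fr\nmid p$ lie in one finite set of algebraic numbers. After replacing $s$ by a power, this set contains no root of unity other than $1$.

Write $g\in ws^aI'$ with $w\in W_v$ and $a\in\widehat\bZ$, and choose integers $e\geq1$ and $b$ with $w^e\in s^bI'$. Put $d=b+ea\in\widehat\bZ$. If $d=0$, then $g^e\in I'$, so $g$ lies in the inertia group. In that case we take $w=g$ and $a=b=0$.

On the semisimplification of $V_\fr|_{D_v}$, the group $I'$ acts trivially, and $w$ commutes with $s$. Let $(\alpha_j,\beta_j)$, $1\leq j\leq n+2$, be their joint eigenvalues. Then
\[\alpha_j^e=\beta_j^b,\qquad\text{and the eigenvalues of $\rho_\fr(g)$ are }\ y_j=\alpha_j\beta_j^a.\]
The multiset of pairs is stable under inversion. Its entries lie in a finite Galois-stable set $E\subset\Qbar^\times$ that does not depend on $\fr$.

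For all $k,l\in\bZ$, the number $\alpha_j^k\beta_j^l$ is an eigenvalue of an element of $W_v$. So it is not a negative real number other than $-1$. It follows that
\begin{equation}\label{eq:odd}
\begin{gathered}
\text{if $|\beta_j|\neq1$ and $\beta_j/\bar\beta_j$ is a root of unity,}\\
\text{then $\alpha_j/|\alpha_j|$ and $\beta_j/|\beta_j|$ are roots of unity of odd order.}
\end{gathered}
\end{equation}

\emph{Step 2: the choice of $\fr$.} Let $M/\bQ$ be a finite Galois extension containing $F$ and the square roots of $-1$, $\Delta$, $a_g$, and of $\xi$ and $|\xi|$ for all $\xi\in E$. We take a large prime $r$, with a place of $\Qbar$ above it whose Frobenius is complex conjugation on $M$, and let $\fr$ be the induced prime of $F$. Then $F_\fr=\bQ_r$ and $r\equiv3\pmod4$. The numbers $\Delta$, $a_g$ and $|\xi|$ reduce to squares in $\bF_r^\times$, which have odd order. Since $w$ and $s$ act on a $\bQ_r$-vector space, the multiset of pairs $(\alpha_j,\beta_j)$ is stable under complex conjugation.

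If $d\neq0$ we impose one more condition. Fix a prime power $q^k$ that does not divide $2d$. We require that, for every $\xi\in E$ for which $u=\xi/\bar\xi$ is not a root of unity, the order of the reduction of $u$ is divisible by $q^k$.

To arrange this, let $k'$ be large, put $M'=M(\mu_{q^{k'}})$, and choose $q^{k'}$-th roots $u'$ of the numbers $u$. By Kummer theory, $[M'(u'):M']\to\infty$ with $k'$. So the proportion of $\kappa\in\Gamma_{M'}$ for which $\kappa(u')/u'$ has order less than $q^k$ tends to zero. Choose $\kappa$ such that this order is at least $q^k$ for every $u$. By Chebotarev's theorem, we may let Frobenius act on the Galois closure of the field generated by $M'$ and the $u'$ as $\kappa$ followed by complex conjugation. Then $q^{k'}\mid r+1$. As $|u'|=1$, we get
\[u^{(r+1)/q^{k'}}=u'^{\,r+1}\equiv u'/\kappa(u'),\]
which gives the required divisibility.

\emph{Step 3: the multiplicity of $-1$.} Let $J$ be the set of $j$ for which $y_j$ reduces to $-1$. We claim that $\alpha_j=-1$ and $|\beta_j|=1$ for all $j\in J$.

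If $d=0$, then $y_j=\alpha_j$, so $\alpha_j=-1$ once $r$ is large. Suppose $|\beta_j|\neq1$. By \eqref{eq:odd}, $\beta_j$ is not real. Inversion and conjugation then give four distinct pairs with first entry $-1$, and $v$ is exceptional.

If $d\neq0$, then $\beta_j^{2d}=y_j^{2e}\equiv1$. Applying Frobenius gives $(\beta_j/\bar\beta_j)^{2d}\equiv1$, so $\beta_j/\bar\beta_j$ is a root of unity by Step 2. If $|\beta_j|\neq1$, then \eqref{eq:odd} shows that the reduction of $y_j$ has odd order, a contradiction. So $\beta_j$ is a root of unity, and hence $\beta_j=1$. Again $\alpha_j=-1$ for large $r$.

This proves the claim. Since the $\alpha_j$ are the eigenvalues of $w\in W_v$, we have $|J|\leq2$, and $J$ is empty if $v$ is quiet. Also $|J|$ is even, because the determinant is $1$.

\emph{Step 4: anisotropy.} Let $\bar g$ be the reduction of $\rho_\fr(g)$ and $W$ its generalized $(-1)$-eigenspace. We may assume $\dim W=2$. Zassenhaus' formula \cite{Zas} states that, modulo squares,
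\[\theta(\bar g)=\det(W)\prod_{j\notin J}\frac{1+y_j}{2}.\]
The left side is a square by Lemma \ref{lem:spinor}. We show that the product is a square.

Consider the indices $j\notin J$ with $|\beta_j|=1$, and hence $|\alpha_j|=1$. Those with $(\alpha_j,\beta_j)=(1,1)$ contribute $1$. The others come in inverse pairs. Such a pair contributes $((y'+y'^{-1})/2)^2$, where $y'$ is the reduction of $\sqrt{\alpha_j}(\sqrt{\beta_j})^a$. Frobenius inverts $y'$, so this is a square in $\bF_r$.

The remaining indices contribute $\prod_{|\beta_j|>1}(1+y_j)^2/(4y_j)$. The multiset of pairs in this product is stable under conjugation, so $\prod(1+y_j)\in\bF_r$. A pair fixed by conjugation has positive entries, by \eqref{eq:odd}. Therefore $\prod y_j=\prod|\alpha_j|\,|\beta_j|^a$, which is a square.

Thus $\det W$ is a square. As $r\equiv3\pmod4$, the plane $W$ is anisotropic.
\end{proof}

\section{Hilbert symbols at the finite places}\label{sec:finite}

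In this section and the next we assume that both alternatives of Theorem \ref{thm:main} fail. So no place is exceptional, and in particular $\dim V^-=2$. By (S3), for almost all $v$, every $\rho_\fr$ of different residue characteristic is unramified at $v$. So almost all finite places are quiet.

\subsection{The construction}

Let $\Sigma$ be the finite set consisting of the finite places that are not quiet and the infinite places not above $\tau$. Put $\Delta=-\det V^-$, which is positive at $\tau$. Lemma \ref{lem:aux} and the compactness of $D_v$ give a finite set $\cR$ of good primes with the following properties:
\begin{itemize}
\item $V^-$ is a hyperbolic plane at every $\fr\in\cR$;
\item for every $g$ in a decomposition group at a place of $\Sigma$, there is $\fr\in\cR$ such that $\rho(g)$ negates no nonzero isotropic vector of $\Lambda/\fr\Lambda$.
\end{itemize}

By weak approximation, choose $\lambda\in V^-\cap\Lambda$ such that $m=Q(\lambda)$ is totally positive and has valuation $1$ at every $\fr\in\cR$. Choose $N\geq3$ divisible by all $\fr\in\cR$, with $2\lambda\notin N\Lambda$. Put $K=K(N)$ and $Y=Y_N$.

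Let $L_1$ be the fixed field of the stabilizer of $\{\pm\lambda\}$ modulo $N$. Define $\chi:\Gamma_{L_1}\to\{\pm1\}$ by $\rho(\sigma)\lambda\equiv\chi(\sigma)\lambda\pmod N$. Since $c\lambda=-\lambda$, the field $L_1$ is real and $\chi$ cuts out a quadratic extension $L_2$. The vector $\lambda$ is nonzero and isotropic modulo each $\fr\in\cR$. Hence
\begin{equation}\label{eq:split}
\text{every place of $L_1$ above $\Sigma$ splits in $L_2$.}
\end{equation}

Choose distinct good primes $\fl_1,\fl_2\nmid N$ at which $V^-$ is hyperbolic. Let $\delta_k\in\SO(V^-)(F_{\fl_k})$ act on one isotropic line by a uniformizer, and let $T_k$ be the Hecke operator of $K\delta_kK$. The cosets $s\in K\delta_kK/K$ correspond to the $\fl_k$-neighbors of $\Lambda$, and so to the isotropic lines of $\Lambda/\fl_k\Lambda$. On rational functions $f$ on $Y$, and on $K$-invariant compactly supported locally constant functions $\psi:V\otimes\bA_f\to\bF_2$, we set
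\[(T_kf)([z,g])=\prod_sf([z,gs]),\qquad (T_k\psi)(\mu)=\sum_s\psi(s^{-1}\mu).\]
The polynomial ring $R=\bF_2[T_1,T_2]$ then acts on the functions $\psi$, on rational functions modulo squares, and on divisors modulo $2$.

Let $Z[\psi]$ be the divisor modulo $2$ on $Y$ whose pullback to $\cD\times\{g\}$ is
\begin{equation}\label{eq:pullback}
\sum_{\nu\in V,\ Q(\nu)=m}\psi(g^{-1}\nu)\,\cD_\nu .
\end{equation}
The map $\psi\mapsto Z[\psi]$ is $R$-linear. Let $\varphi$ be the characteristic function of $\lambda+N\widehat\Lambda$. Then $Z[\varphi]$ is defined over $L_1$. The group $\Pic(Y_{L_1})$ is finitely generated, by the theorems of Mordell--Weil and N\'eron--Severi. So there are a nonzero $P_0\in\bF_2[T_1]$ and a rational function $\Psi$ on $Y_{L_1}$ with $\operatorname{div}\Psi\equiv Z[P_0\varphi]$. For every $P\in R$ we get
\[\operatorname{div}(P\Psi)\equiv Z[PP_0\varphi]\pmod 2.\]
This divisor is supported on finitely many $Z_N(\mu)$ with $\mu$ in
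\[\Omega=\{\mu:Q(\mu)=m,\ \mu_\fr\in\lambda+N\Lambda_\fr\text{ for all }\fr\neq\fl_1,\fl_2\}.\]
Note that $\Omega\cap-\Omega=\emptyset$, and that $\rho(\sigma)\Omega=\chi(\sigma)\Omega$ for $\sigma\in\Gamma_{L_1}$.

Near any point off these divisors, $P\Psi$ is a unit times a square. It therefore has a well-defined value modulo squares there. For a place $v$ of $L_1$, define a linear form $a_v:R\to\bF_2$ by the Hilbert symbol
\[a_v(P)=\bigl((P\Psi)(x),\,L_2/L_1\bigr)_v .\]
Call a linear form on $R$ \emph{finite} if it vanishes on an ideal of finite index. A finite sum of finite forms is finite.

\subsection{A single place}

\begin{prop}\label{prop:each}
For every finite place $v$ of $L_1$, the form $a_v$ is finite.
\end{prop}
\begin{proof}
By \eqref{eq:split}, we may assume that $v$ lies above a quiet place. Let $D\subset\Gamma_{L_1}$ be a decomposition group at $v$. Lemma \ref{lem:aux} and compactness give finitely many primes $\fr\nmid m$, of arbitrarily large residue characteristic, such that each $\sigma\in D$ has no eigenvalue $-1$ modulo one of them. So there is a multiple $N'$ of $N$, prime to $\fl_1\fl_2$, such that
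\[\rho(\sigma)\mu\notin-K(N')\mu\qquad\text{for all }\sigma\in D,\ \mu\in\Omega.\]

Let $Y'$ be the base change of $Y_{N'}$ to $L_{1,v}$. Let $\mathcal A(P)$ be the class of the quaternion algebra $(P\Psi,\chi)$ at the generic points of $Y'$. It can ramify only along components of the divisors $Z_{N'}(\mu)$ with $\mu\in\Omega$. Suppose that $\sigma\in D$ fixes a geometric component of such a divisor. By \eqref{eq:unique} and the choice of $N'$, we have $\rho(\sigma)\mu\in K(N')\mu\subset\Omega$, so $\chi(\sigma)=1$. Thus $\chi$ is trivial over the function field of every such component, and all residues of $\mathcal A(P)$ vanish. By purity, $\mathcal A(P)\in\Br(Y')[2]$. This group is a quotient of $H^2(Y',\mu_2)$, which is finite because $L_{1,v}$ is a $p$-adic field.

The operators $T_k$ commute with pullback to $Y'$. By the projection formula, $\mathcal A(T_kP)$ is obtained from $\mathcal A(P)$ by restriction and corestriction along the Hecke correspondence. So the kernel of $P\mapsto\mathcal A(P)$ is an ideal of finite index. Finally, $x$ is a rational point of $Y'$, and $a_v(P)$ is the invariant of $\mathcal A(P)$ at $x$.
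\end{proof}

\subsection{Almost all places}

\begin{prop}\label{prop:almost}
The form $a_v$ is zero for all but finitely many $v$.
\end{prop}
\begin{proof}
Fix a prime $\fr$. For a sufficiently divisible integer $C$, there is a smooth model $\cY$ of $Y_{L_1}$ over $\cO_{L_1}[1/C]$ with the following properties:
\begin{itemize}
\item $x$ extends to a section, and $\chi$ is unramified outside $C$;
\item $T_1$ and $T_2$ extend to finite \'etale correspondences;
\item $\operatorname{div}\Psi$ has no vertical component;
\item $\bV_\fr$ extends to a lisse sheaf.
\end{itemize}
The last property is obtained by spreading out the cover and the abelian scheme of (S3). The second and third imply that the odd part $\cB_P$ of the divisor of $P\Psi$ on $\cY$ is horizontal, for every $P\in R$.

Let $\cB$ be the normalization of an irreducible component of $\cB_P$. We claim that $\bV_\fr\otimes\chi$ has a nonzero section on $\cB$. Take a very general complex point of $\cB$, generic over $L_1$, and lift it to $y\in Z(\mu)$ with $\mu\in\Omega$. If $\sigma\in\Aut(\bC/L_1)$ fixes this point, write $\sigma(y)=yh$ with $h\in K\rho(\sigma)$. Since $\sigma(y)\in Z(\mu)$, we have $y\in Z(h\mu)$, and so $h\mu=\pm\mu$. The sign is $\chi(\sigma)$, because $h\Omega=\chi(\sigma)\Omega$. Thus $\mu_\fr$ defines a section at the generic point. It extends because $\cB$ is normal.

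Now let $v\nmid C$ lie above a quiet place. If $v$ splits in $L_2$, then $a_v=0$. Suppose that $v$ is inert, so that $a_v(P)$ is the parity of the valuation of $(P\Psi)(x)$. Let $\bar x$ be the reduction of $x$. If a point of $\cB$ above $\bar x$ had odd degree over the residue field of $v$, the claim would give a power of Frobenius with eigenvalue $-1$ under $\rho_\fr$. So all these points have even degree.

In the henselian local ring of $\cY$ at $\bar x$, which is regular, $P\Psi$ is a unit times a square times a product of prime elements $f$. These prime elements correspond to the points of the normalization of $\cB_P$ above $\bar x$. Over the unramified quadratic extension of $L_{1,v}$, each such point splits into two conjugate points. So each $f$ becomes a unit times a product of two conjugate functions, and $f(x)$ has even valuation. Hence $a_v(P)=0$.
\end{proof}

\section{Hilbert symbols at the real place}

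Let $a_\tau$ be the sum of the $a_v$ over the places of $L_1$ above $\tau$. We show that $a_\tau$ is not finite.

\subsection{Step functions}

Let $\sigma_1=1,\sigma_2,\dots,\sigma_l\in\Gamma_L$ represent the $L$-embeddings $L_1\to\bR$ at which $L_2$ is complex. As $L$ has only one real place above $\tau$, these are the only places that contribute to $a_\tau$. The classes $\lambda_j=\rho(\sigma_j)\lambda$ modulo $N$ are distinct up to sign, and $c\lambda_j\equiv-\lambda_j$. The conjugate $\Psi_j=\sigma_j(\Psi)$ is a function on $Y_\bR$. Its divisor modulo $2$ is $Z[P_0\varphi_j]$, where $\varphi_j$ is the characteristic function of $\lambda_j+N\widehat\Lambda$. For a general point $y\in Y(\bR)$, put
\[f_P(y)=\#\{j:(P\Psi_j)(y)<0\}\bmod 2 .\]
Then $a_\tau(P)=f_P(x)$.

A plane $z$ with $cz=\bar z$ is spanned by vectors $e^\pm\in V_\bR^\pm$ of norm $-1$. The component of this locus through $z_0$ is a product $H^+\times H^-$ of hyperbolic spaces of dimensions $n-1$ and $1$. Identify $H^-$ with $\bR$ by arc length, and let $t_0$ be the coordinate of $z_0$. For $\nu\in V^-$ of norm $m$, let $t_\nu\in H^-$ be the point orthogonal to $\nu$. Since $x$ is general, $t_0\neq t_\nu$ for every $\nu$.

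Let $G_c$ be the group of points of $\SO(V^+)\times\SO(V^-)$ over $F_{\fl_1}\times F_{\fl_2}$. Complex conjugation acts on $Y(\bC)$ by $[z,g]\mapsto[\bar z,gc]$. So $[z,g]$ is real when $z\in H^+\times H^-$ and $g\in G_c$. By a \emph{step function} we mean a locally constant $\bF_2$-valued function on the complement of a locally finite subset of $\bR$, extended across all points where it does not jump.

\begin{lemma}\label{lem:step}
For $P\in R$ and $g\in G_c$ there is a step function $h_{P,g}$ such that $f_P([z,g])=h_{P,g}(t)$ for all general $z=(e^+,t)$. Its jumps are among the points $t_\nu$, with $\nu$ in a lattice of $V^-$ depending on $P$ and $g$. It jumps at $t_\lambda$ if and only if $(PP_0\varphi)(g^{-1}\lambda)=1$.
\end{lemma}
\begin{proof}
The pullback of $P\Psi_j$ to $\cD\times\{g\}$ is real on $H^+\times H^-$. Its divisor modulo $2$ is \eqref{eq:pullback} with $\psi=PP_0\varphi_j$. Let $\nu=\nu^++\nu^-$ occur in this sum. Then $c\nu\equiv-\nu\not\equiv\nu\pmod N$, so $\nu^-\neq0$. The intersection of $\cD_\nu$ with $H^+\times H^-$ is given by $(\nu^+,e^+)=(\nu^-,e^-)=0$.

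If $\nu^+\neq0$, this intersection is empty or of codimension two, so it causes no change of sign. If $\nu^+=0$, it is the wall $H^+\times\{t_\nu\}$, and a real local equation of $\cD_\nu$ changes sign across it. This proves the first two claims.

The wall at $t_\lambda$ arises only from $\nu=\pm\lambda$. By the congruences modulo $N$, only $\nu=\lambda$ and $j=1$ can contribute to it.
\end{proof}

For $i=(i_1,i_2)\in\bZ^2$, write $\delta^i=\delta_1^{i_1}\delta_2^{i_2}$. Let $S_1,S_2$ be the two shift operators on functions of $i\in\bZ^2$.

\begin{lemma}\label{lem:shift}
Replacing $P$ by $T_kP$ applies $S_k+S_k^{-1}$ to each of the functions $i\mapsto h_{P,\delta^i}$ and $i\mapsto(P\varphi)(\delta^{-i}\lambda)$.
\end{lemma}
\begin{proof}
Write $\fl=\fl_k$, $q=|\cO_F/\fl|$ and $g=\delta^i$. The involution $c$ permutes the cosets $s\in K\delta_kK/K$. The fixed cosets correspond to the isotropic lines contained in an eigenspace of $c$ on $\Lambda/\fl\Lambda$. The $(-1)$-eigenspace gives $s=\delta_k^{\pm1}$. The $(+1)$-eigenspace gives $(q^{n-1}-1)/(q-1)$ cosets, with representatives in $\SO(V^+)(F_\fl)$. This number is even, since $n$ and $q$ are odd. We show that only $s=\delta_k^{\pm1}$ contribute.

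Consider $h$ first. Two cosets exchanged by $c$ give complex conjugate values, whose product is positive. Now let $s,s'$ be two cosets from the $(+1)$-eigenspace, so that $n\geq3$. The integral spin group of $\Lambda_\fl\cap V_\fl^+$ is transitive on the isotropic lines modulo $\fl$. The group $\Spin(V^+)$ is noncompact at $\tau$. So strong approximation gives $\gamma$ in the image of $\Spin(V^+)(F)$ with $\gamma sK=s'K$. Then $[z,gs']=[\gamma^{-1}z,gs]$. As $\gamma$ preserves $H^+$ and acts trivially on $H^-$, we get $h_{P,gs'}=h_{P,gs}$. An even number of equal terms cancel.

Next consider $P\varphi$. This function is unchanged when the $\fl$-component of its argument is negated, and $c$ negates $g^{-1}\lambda$. So cosets exchanged by $c$ give equal terms. The representatives in $\SO(V^+)(F_\fl)$ all fix $g^{-1}\lambda$, so their terms cancel as well.
\end{proof}

\subsection{Failure of finiteness}

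\begin{prop}\label{prop:real}
The form $a_\tau$ is not finite.
\end{prop}
\begin{proof}
Suppose that $a_\tau$ vanishes on an ideal of finite index. This ideal contains a nonzero $P\in\bF_2[T_1]$. Put $h_i=h_{P,\delta^i}$. Each $S_k^j+S_k^{-j}$ is a polynomial in $S_k+S_k^{-1}$. So Lemma \ref{lem:shift} gives, for all integers $i_1,i_2$,
\begin{equation}\label{eq:sym}
h_{(i_1,0)}(t_0)+h_{(-i_1,0)}(t_0)=0,\qquad\sum_{\pm,\pm}h_{(\pm i_1,\pm i_2)}(t_0)=0.
\end{equation}

The function $i_1\mapsto\varphi(\delta_1^{-i_1}\lambda)$ is nonzero and has finite support. It stays nonzero under the nonzero Laurent polynomial $(PP_0)(S_1+S_1^{-1})$. By Lemmas \ref{lem:step} and \ref{lem:shift}, we can therefore fix $i=(i_1,0)$ such that $h_i$ jumps at $t_\lambda$.

Let $\Gamma$ be the group of elements of $\SO(V^-)(F)$ lying in the identity component at $\tau$. It acts faithfully on $H^-=\bR$ by translations. By the finiteness of class numbers of tori, there are $e\geq1$ and $\gamma_k\in\Gamma\cap\delta_k^eK$ for $k=1,2$. Let $\gamma_k$ act as translation by $b_k$. For all $i',j\in\bZ^2$ we then have
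\begin{equation}\label{eq:translate}
h_{i'+ej}(t)=h_{i'}(t-j_1b_1-j_2b_2).
\end{equation}
We claim that the step function
\begin{equation}\label{eq:const}
u\longmapsto h_i(t_0-u)+h_{-i}(t_0+u)
\end{equation}
is constant.

Suppose that $V^-$ is anisotropic. By Dirichlet's unit theorem, $\Gamma\cap K$ contains a translation by some $\eta\neq0$, and $\eta$ is a period of every $h_{i'}$. No nonzero power of $\gamma_1$ lies in $K$, so $b_1/\eta$ is irrational. By \eqref{eq:translate} and the first relation in \eqref{eq:sym}, the function \eqref{eq:const} vanishes on the dense set $\bZ b_1+\bZ\eta$.

Suppose that $V^-$ is isotropic, so that $F=\bQ$. A lattice in $V^-$ has only finitely many vectors of norm $m$. So every $h_{i'}$ is constant near $+\infty$ and near $-\infty$. The elements $\gamma_1$ and $\gamma_2$ are multiplicatively independent, so $b_1/b_2$ is irrational. Given $u$ outside a finite set, choose a sequence of $j\in\bZ^2$ with $j_1b_1+j_2b_2\to u$ and $j_1b_1-j_2b_2\to+\infty$. Apply the second relation in \eqref{eq:sym} to $i+ej$. By \eqref{eq:translate}, two of its terms eventually add up to the value of \eqref{eq:const} at $u$. The other two eventually add up to $h_i(-\infty)+h_{-i}(+\infty)$, which does not depend on $u$. This proves the claim.

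Since $h_i$ jumps at $t_\lambda$, the claim shows that $h_{-i}$ jumps at $2t_0-t_\lambda$. Hence $2t_0-t_\lambda=t_\nu$ for some $\nu\in V^-$ of norm $m$. Let $e_0\in V_\bR^-$ be the vector with coordinate $t_0$, and let $\iota$ be the reflection of $V_\bR^-$ that fixes $e_0$. Then $\iota\lambda=\pm\nu$. So $\lambda+\iota\lambda$ lies in $V^-$ and is a multiple of $e_0$. It is nonzero because $t_\lambda\neq t_0$. Its orthogonal complement in $V^-$ is then an $F$-line orthogonal to $z_0$. This contradicts the assumption that $x$ is general.
\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that both alternatives fail, and construct the forms $a_v$ as in \S\ref{sec:finite}. Hilbert reciprocity over $L_1$ gives $\sum_va_v(P)=0$ for every $P\in R$. The infinite places not above $\tau$ contribute nothing, by \eqref{eq:split}. By Propositions \ref{prop:each} and \ref{prop:almost}, $a_\tau$ is therefore a finite sum of finite forms. This contradicts Proposition \ref{prop:real}.
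\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
By Lemma \ref{lem:K3} and Theorem \ref{thm:main}, there are infinitely many $v$ at which a power of Frobenius has eigenvalue $-1$ on some $V_\fr$. In an odd special orthogonal group, $-1$ has even multiplicity and $1$ is always an eigenvalue. So at least three eigenvalues of Frobenius on $V_\fr$ are roots of unity.

For almost all $v$, the number of such eigenvalues does not depend on $\fr$. Indeed, over a finite extension of $L$, the conjugacy class of Frobenius in the Mumford--Tate group of the Kuga--Satake variety is defined over $\bQ$ and independent of the coefficient prime, at all odd places of good reduction \cite{KZ}. This group acts $F$-linearly on $V$.

Summing over the primes $\fr$ above one rational prime $r$, we find at least $3[F:\bQ]$ roots of unity among the eigenvalues of Frobenius on $T(1)\otimes\bQ_r$. The Tate conjecture for K3 surfaces in odd characteristic \cite{MP15} now gives $\rk X_v\geq\rk X+3[F:\bQ]$.
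\end{proof}

\begin{rem}\label{rem:end}
Exceptional places are a real restriction. A quadratic space of dimension at least three over a finite field is isotropic, so Lemma \ref{lem:aux} fails when $-1$ has multiplicity four or more. At a real place of this kind, $H^-$ has dimension greater than one and the argument of Proposition \ref{prop:real} breaks down.

For the Kummer surface of an abelian surface of Picard rank one, the real places are never exceptional. For a K3 surface over $\bQ$ of Picard rank one with $F=\bQ$, the real place is non-exceptional exactly when $X(\bR)$ has Euler characteristic $-16$ or $18$. Moreover, when $n\geq3$, a prime at which inertia acts on $T$ through a reflection is exceptional, because the twist turns the reflection into its negative. This happens at a prime where a regular model acquires one node. Theorem \ref{thm:K3} therefore does not settle the question of \cite{CT} for a typical quartic surface.
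\end{rem}

\end{document}
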